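\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\qct}{\tilde q_{\mathrm c}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{\scshape Kinetically constrained models out of equilibrium:\\ beyond the perturbative regime}
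\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study kinetically constrained models out of equilibrium without assuming that the density $q$ of facilitating sites is close to $1$ or that the constraint is oriented. In dimensions one and two we prove linear time precutoff, in a box with facilitating boundary condition, for every update family and every $q$ above the threshold for positivity of the spectral gap. For critical models, such as the Fredrickson--Andersen 2-spin facilitated model on $\Z^2$, this means all $q>0$. For non-cooperative models the result holds in every dimension. We also prove that the Fredrickson--Andersen 1-spin facilitated model on $\Z^d$ converges exponentially fast to equilibrium, for all $d$ and $q>0$, from any configuration containing a facilitating site. The proofs rest on a bound on the flux of relative entropy, a maximum principle on the space of probability measures and a renormalisation to a perturbed cellular automaton.
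\end{abstract}

\section{Introduction}
In a kinetically constrained model (KCM) each site is resampled from a Bernoulli law of parameter $q$, but only when a suitable pattern of facilitating sites is present next to it. These models were proposed to describe glassy dynamics \cite{FA}, and \cite{Book} is a recent mathematical account. The stationary process is now well understood. Much less is known for other initial conditions, because KCM are neither attractive nor hypercontractive.

Hartarsky and F.~Toninelli \cite{HT} proved two theorems for general KCM with $q$ close to $1$: the mixing time in a box with facilitating boundary is linear in its side, and the infinite volume process started from a Bernoulli measure converges exponentially fast to equilibrium. They expected both to hold throughout the ergodic phase, and hoped for a renormalisation reducing that phase to a perturbative problem. For oriented models, linear mixing in the whole phase was recently obtained by Chleboun \cite{Chl}. Orientation excludes all critical models, as well as the Fredrickson--Andersen ones.

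We prove linear mixing, wherever the spectral gap is positive, for all update families in dimension at most two, and for all non-cooperative families in any dimension (Theorem~\ref{th:mixing}). We further prove exponential convergence of the 1-spin facilitated model at all densities (Theorem~\ref{th:convergence}), and convergence of every two-dimensional KCM after a small quench (Theorem~\ref{th:quench}).

The method does not couple different initial conditions. It follows the relative entropy of the marginals of the process in a family of nested regions. Its main new ingredient is a proof that in two dimensions equilibrium invades any configuration strictly faster than diffusively (Section~\ref{sec:erosion}). This provides a renormalisation of the kind hoped for in \cite{HT}. We do not obtain the conjectures in full. Cooperative non-oriented models in dimension at least three remain open, as do large quenches for general update families (see Remark~\ref{rem:open}).

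\section{Models}
\subsection{Update families}
We write $|x|$ for the supremum norm, $A^{+s}$ for the set of sites within distance $s$ of $A\subset\Z^d$, and $B_s=\{0\}^{+s}$. An \emph{update family} $\cU$ is a finite non-empty collection of finite non-empty subsets of $\Z^d\setminus\{0\}$, called \emph{rules}. Its \emph{range} $\rho$ is the largest norm of an element of a rule. Sites in state $1$ are \emph{infected} (facilitating) and those in state $0$ are \emph{healthy}. The \emph{constraint} $c_x(\eta)$ is the indicator that $x+U$ is entirely infected in $\eta$ for some $U\in\cU$.

A direction $u$ is \emph{unstable} if some rule lies in $\{x:\langle x,u\rangle<0\}$. The family is \emph{oriented} if all rules lie in one such half-space. We refer to \cite[Section 2.1]{HT} for the division into supercritical, critical and subcritical families, which is only used in the discussion. The rules of the Fredrickson--Andersen $j$-spin facilitated model (FA-$j$f) are the sets of $j$ nearest neighbours of the origin.

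\emph{Bootstrap percolation} (BP) infects at each step all sites whose constraint is satisfied, and heals none. Let $[S]$ be the set of sites eventually infected starting from $S$. We call $\cU$ \emph{non-cooperative} if $S+v\subset[S]$ for some finite non-empty $S$ and some $v\in\Z^d\setminus\{0\}$. For $d\le2$ these are the supercritical families \cite{BSU}.

\subsection{Kinetically constrained models}
Fix $q\in(0,1)$. Each site has a Poisson clock of rate $1$. When the clock of $x$ rings and $c_x=1$, the state of $x$ is resampled from $\mathrm{Ber}(q)$. We denote the semigroup by $P_t$. On $\Z^d$ the product measure $\mu_q$ is reversible, and $\qct$ is the infimum of the values of $q$ for which the spectral gap is positive.

In the proofs we always work in an arbitrary finite set $\Lambda$, with all other sites permanently infected. The reversible measure $\mu$ is then the product of $\mathrm{Ber}(q)$ on $\Lambda$ and $\delta_1$ elsewhere. If $\cU$ has an unstable direction, this chain is irreducible. We write $\Var_A$ for the variance under $\mu$ given the sites outside $A$, and set $\cE_x(g)=\mu(c_x\Var_xg)$. Constants $c,C>0$ may change from line to line. They depend on $\cU$ and $q$, but never on $\Lambda$ or the initial condition.

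For a positive measure $\sigma$, let $|\sigma|$ be its mass. Let $\|\cdot\|_A$ be the total variation distance between marginals on $A$, and say that $\sigma\le\sigma'$ \emph{on $A$} if the marginals are so ordered. Any $\sigma$ can be split into positive measures as
\begin{equation}\label{eq:split}
\sigma=\sigma'+\sigma'',\qquad \sigma'\le|\sigma|\mu\text{ on }A,\qquad|\sigma''|=\big\|\sigma-|\sigma|\mu\big\|_A.
\end{equation}
The \emph{mixing time} is $\tmix(\delta)=\inf\{t:\max_\eta\|\delta_\eta P_t-\mu\|_\Lambda\le\delta\}$.

We need two known facts. Say that $x$ is \emph{reached} from $A$ by time $t$ if there is a path from $A$ to $x$, with steps of length at most $\rho$, along which the clocks outside $A$ ring successively before time $t$. \emph{Finite speed of propagation} is the elementary fact that, for some $v_0$ and all $s\ge v_0t$, a site $x$ is reached from outside $\{x\}^{+s}$ by time $t$ with probability at most $e^{-s}$. Secondly, if $d\le 2$ and $q>\qct$, then $\cU$ has an unstable direction \cite[Section 2.2]{HT}, and by \cite[Theorems 3.5 and 3.7]{Har}
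\begin{equation}\label{eq:BP}
\mu_q(\text{BP does not infect }0\text{ in }t\text{ steps})\le Ce^{-ct}.
\end{equation}

\subsection{Cellular automata with death}
Let $\phi:\{0,1\}^{\Z^2}\to\{0,1\}$ be non-decreasing and local. The \emph{$\phi$-automaton with $\delta$ death} is given by $\omega_Z(k+1)=\phi(\omega_{Z+\cdot}(k))$, except that each space-time point is independently set to $0$ with probability $\delta$. We call $\phi$ an \emph{eroder} if, without deaths, any finite set of zeros eventually disappears. Let $\bar\omega$ be the stationary automaton started from its upper invariant measure. The next result is based on Toom's contours \cite{Toom,SST}.

\begin{theorem}[{\cite[Corollary 9.5]{HT}}]\label{th:Toom}
Let $\phi$ be an eroder and $\kappa>0$. Join two space-time zeros of $\bar\omega$ if their distance is at most $\kappa$. There exist $c_0,\delta_0>0$ such that, for $\delta\le\delta_0$ and $s\ge0$, the cluster of any given point has diameter at least $s$ with probability at most $\delta^{c_0(s+1)}$.
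\end{theorem}

We also use the Liggett--Schonmann--Stacey theorem \cite[Theorem 1.3]{LSS}. It implies that a field of events on $\Z^2$ with bounded range of dependence and probabilities at most $p$ is dominated by an i.i.d.\ field of parameter $Cp^c$, where $C$ and $c$ depend only on the range.

\section{Results}
Our main theorem concerns the mixing time.

\begin{theorem}[Linear mixing]\label{th:mixing}
Let $\cU$ be an update family and $q\in(0,1)$. Assume that
\begin{itemize}
\item[(a)] $d\le2$ and $q>\qct$; or
\item[(b)] $d$ is arbitrary and $\cU$ is non-cooperative.
\end{itemize}
Then there exists $C=C(\cU,q)$ such that, for all $\delta\in(0,1)$ and $n$ large enough, the KCM on $\{1,\dots,n\}^d$ with infected boundary condition satisfies
\[n/C\le\tmix(\delta)\le Cn.\]
\end{theorem}

\begin{remark}
Critical and supercritical families have $\qct=0$, so for them (a) covers all $q\in(0,1)$. For subcritical families, $\qct$ is known to equal the ergodicity threshold in the oriented case, and this is conjectured in general (see \cite[Remark 3.4]{HT}).
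\end{remark}

The next two theorems are in infinite volume. The first one applies to FA-1f in any dimension.

\begin{theorem}[Exponential convergence]\label{th:convergence}
Assume that $[\{0\}]=\Z^d$ and let $q\in(0,1)$. There exists $c>0$ such that for every $z\in\Z^d$, every configuration $\eta$ with $\eta_z=1$ and every $t\ge0$,
\[\|\delta_\eta P_t-\mu_q\|_{z+B_{ct}}\le e^{-ct}/c.\]
\end{theorem}

Thus $\nu P_t\to\mu_q$ for every $\nu$ that gives no mass to the all-healthy configuration. The convergence of local averages is exponential if the distance from $0$ to the nearest infection has an exponential tail under $\nu$, for instance if $\nu=\mu_p$ with $p>0$. This proves Conjectures 1 and 2 of Martinelli, Shapira and C.~Toninelli \cite{MST}, stated there for FA-1f on $\Z$, in all dimensions.

\begin{theorem}[Small quenches]\label{th:quench}
Let $d=2$, let $\cU$ be any update family and let $q\in(\qct,1)$. There exist $\varepsilon,c>0$ such that for $|p-q|\le\varepsilon$, finite $A\subset\Z^2$ and $t\ge0$,
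\[\|\mu_pP_t-\mu_q\|_A\le|A|\exp(-ct^{1/4})/c.\]
\end{theorem}

\begin{remark}\label{rem:open}
One expects Theorem~\ref{th:mixing}(a) to hold in all dimensions. Our proof uses $d=2$ essentially, and Remark~\ref{rem:d} shows where. One also expects Theorem~\ref{th:quench} to hold for all $p>\qct$, with exponential decay. We prove neither statement.
\end{remark}

\section{Background}
A positive spectral gap gives $\tmix=O(n^d)$, which is sharp for $d=1$. In higher dimensions, linear mixing at all densities was proved for the East model in \cite{CFM}. For general oriented families with a positive gap, the bound $O(n\log n)$ of \cite{CM} was improved to $O(n)$ in \cite{Chl}. Lin and Smith \cite{LS} went on to prove cutoff and a shape theorem for the North-East model. These works use the fact that, for an oriented family, a half-space evolves autonomously. For non-oriented families with $d\ge2$, linear mixing was known only for $q$ close to $1$ \cite{HT}. The general statement is \cite[Conjecture 7.30]{Book}, and the case of FA-1f is singled out in \cite{MST}. To our knowledge, nothing better than $O(n^d)$ was available for FA-1f or FA-2f at small $q$.

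Convergence in infinite volume is known at all densities for the East model \cite{CMST,CFM,Mar19}. For FA-1f it was proved for $q>1/2$ in \cite{BCMRT}. Exponential rates for $q$ close to $1$ were obtained for FA-1f in \cite{MV}, for supercritical models in \cite{Mar20} and for all models in \cite{HT}. Small quenches in dimension one were treated in \cite{CMST}.

Our proofs borrow several ideas. Splitting the derivative of the entropy in a box into a bulk term and a boundary term goes back to Holley \cite{Hol}. Holley and Stroock \cite{HS} used it to show that, for $d\le2$, stationary measures of stochastic Ising models are Gibbs. It was adapted in \cite{MST} to identify the stationary measures of one-dimensional KCM. That entropy spreads only diffusively was observed by Fritz \cite{Fritz} for Ginzburg--Landau models. Exponential weights in space were used to prove linear mixing in \cite{GPR}. Lemma~\ref{lem:poincare} is a version, with frozen blocks, of the oriented Poincar\'e inequality of Martinelli and C.~Toninelli \cite{MT}. Lemma~\ref{lem:drift} is inspired by the hole-filling technique for elliptic systems \cite{Wid}, and the restart argument of Section~\ref{sec:noncoop} is of a classical type \cite{Dur}.

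\section{Outline of the proof}
Given nested regions $A_r$, let $H_r$ be the relative entropy of the marginal of the process on $A_r$, and let $D_r$ be the dissipation there. Write $\Delta H_r=H_{r+1}-H_r$, and similarly for $D_r$. The basic estimate (Section~\ref{sec:entropy}) is
\[\dot H_r\le-4D_r+C\sqrt{\Delta D_r\,\Delta H_r}.\]
It implies that a region at equilibrium can be invaded at most diffusively, whatever surrounds it. To make equilibrium advance, we bound $\Delta H_r$ in terms of dissipation, using the Poincar\'e inequalities of Section~\ref{sec:poincare}. For non-cooperative models this gives $\Delta H_r\le CD_{r+C}$, and then $\sum_re^{-\gamma r}H_r$ decays exponentially for small $\gamma$. Theorems~\ref{th:mixing}(b) and~\ref{th:convergence} follow (Section~\ref{sec:noncoop}).

For cooperative models in two dimensions, a whole quadrant can be shielded by one corner. We then have only, roughly, $\Delta H_r\le C\sum_{s\le r}D_s$. With weights $e^{-\gamma r}$, the gain from dissipation and the loss from the boundary are now both of relative order $\gamma^2$. We break this tie in Section~\ref{sec:erosion} by using a concave function of the entropies. Concavity puts extra weight near the foremost corner, wherever it is. This helps only if the position of that corner is nearly deterministic, and a maximum principle lets us assume that it is. The outcome is that equilibrium advances by a distance $R$ in time $R^{2-\alpha}$.

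At one large scale, equilibrium therefore advances in one direction faster than it can retreat in any direction. In Section~\ref{sec:renorm} we turn this into a comparison with an eroder with rare deaths. Theorem~\ref{th:Toom} then gives Theorems~\ref{th:mixing}(a) and~\ref{th:quench} (Section~\ref{sec:assembling}).

\section{Poincar\'e inequalities}\label{sec:poincare}
\subsection{Block systems}
\begin{definition}
Fix integers $n_0,k\ge1$. A \emph{block system} consists of a finite totally ordered set $V$, disjoint non-empty sets $(Q_b)_{b\in V}$ of diameter at most $n_0$, and sets $(Q_b^-)_{b\in V}$. We require that $Q_b^-\cap Q_a=\varnothing$ for $a\ge b$, and that each $Q_a$ meets at most $k$ of the sets $Q_b^-$. Let $\tilde c_b$ be the indicator that BP, started from the infections in $Q_b^-$, infects $Q_b$ within $n_0$ steps.
\end{definition}

Set $\epsilon=1/(4k+4)$. Given $\eta$, we build $W\subset V$ by examining the blocks in order. We put $b$ in $W$ if the $\mu$-probability of $\{\tilde c_b=0\}$, given the state of all sites outside the blocks already in $W$, is at most $\epsilon$. Let $\cW=\bigcup_{b\in W}Q_b$. By induction on $b$, modifying $\eta$ inside $\cW$ does not change $W$. The configuration space is thus partitioned into subcubes, on each of which the sites of $\cW$ are free and the others are fixed. We write $\Var_\cW$ for the variance on the subcube containing $\eta$.

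\begin{lemma}\label{lem:poincare}
Let $Q=\bigcup_{b\in V}Q_b$. There exists $C$, depending only on $\cU,q,n_0$, such that for all $g$ and $x$,
\begin{gather}
\mu(\Var_\cW g)\le C\sum_{y\in Q^{+\rho n_0}}\cE_y(g),\label{eq:poincare}\\
\mu(\Var_xg)\le\mu(\Var_\cW g)+\mu(g^2\one_{x\notin\cW}).\label{eq:onesite}
\end{gather}
\end{lemma}
\begin{proof}
The event $\{x\in\cW\}$ is invariant under flipping $x$, which gives \eqref{eq:onesite}.

For \eqref{eq:poincare}, first work on one subcube, so that all blocks considered are in $W$. Let $\mu_{<b}$ denote the average over the blocks preceding $b$, and set $e_b=\mu(\Var_{Q_b}\mu_{<b}g)$. In the orthogonal (Efron--Stein) decomposition of $g$, $e_b$ is the total weight of the sets of blocks whose first element is $b$. In particular $\sum_be_b=\Var g$. Let $I_b$ be the set of blocks meeting $Q_b^-$, and let $g_b$ be the average of $g$ over the blocks preceding $b$ that are not in $I_b$. Then
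\[\mu_{<b}g=\mu_{<b}(\tilde c_bg)+\mu_{I_b}\big((1-\tilde c_b)g_b\big).\]
Since $\tilde c_b$ does not depend on $Q_b$, the Cauchy--Schwarz inequality gives
\[e_b\le2\mu(\tilde c_b\Var_{Q_b}g)+2\epsilon\,\mu(\Var_{Q_b}g_b)\le2\mu(\tilde c_b\Var_{Q_b}g)+2\epsilon\sum_{a\in I_b\cup\{b\}}e_a.\]
The last step holds because every set contributing to $\mu(\Var_{Q_b}g_b)$ has its first element in $I_b\cup\{b\}$. Summing over $b$ and averaging over subcubes, we get
\[\mu(\Var_\cW g)\le4\sum_{b\in V}\mu(\tilde c_b\Var_{Q_b}g).\]
Finally, take two configurations with $\tilde c_b=1$ that differ only in $Q_b$. Following BP from $Q_b^-$, both can be brought to the same configuration by boundedly many legal flips in $Q_b^{+\rho n_0}$. Hence $\mu(\tilde c_b\Var_{Q_b}g)\le C\sum_{y\in Q_b^{+\rho n_0}}\cE_y(g)$. These neighbourhoods have bounded overlap.
\end{proof}

\subsection{Non-cooperative families}
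Let $S+v\subset[S]$ with $0\in S$. Cut the tube $S+\Z v$ into the blocks where $im\le\langle y,v\rangle<(i+1)m$, and let $Q_i^-$ be the block preceding $Q_i$. For suitable $n_0$, we have $\tilde c_i=1$ whenever $Q_i^-$ contains an infected translate $S+jv$. For large $m$ this has probability at least $7/8$. Let $V$ be an interval of blocks starting from the first one that meets $\Lambda$. Then $W=V$, and translating the tube we obtain
\begin{equation}\label{eq:tube}
\mu(\Var_xg)\le C\sum_{y\in(x-\mathbb Nv)^{+C}}\cE_y(g),\qquad\mathbb N=\{0,1,\dots\}.
\end{equation}
The distinct translates of the tube cover $\Z^d$ with bounded overlap. Applying \eqref{eq:poincare} to each of them gives a gap which is uniform in $\Lambda$:
\begin{equation}\label{eq:gap}
\Var g\le C\sum_x\cE_x(g).
\end{equation}

\subsection{Two dimensions}\label{subsec:2d}
Let $d=2$ and $q>\qct$. Unstable directions form an open set, so there is a rational one. After a change of coordinates in $GL_2(\Z)$, we may assume that some rule $U_0$ lies in $\{x_2<0\}$. This is harmless, as $\Lambda$ is arbitrary.

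Set $M=2\rho+2$ and $N=\{-M,\dots,M\}\times\{-1\}$. For $b\in\Z^2$ let $Q_b=mb+\{0,\dots,m-1\}^2$. The \emph{parents} of $b$ are the elements of $b+N$, and $Q_b^-$ is the union of their blocks. We order blocks by height and take $n_0=3m$ and $k=|N|$.

We claim that $\mu(\tilde c_b=0)\to0$ as $m\to\infty$, uniformly in $\Lambda$ and $b$. By monotonicity it suffices to consider $\mu_q$ and $b=0$. By \eqref{eq:BP}, with high probability BP infects the strip $\{|x_1|\le(M-1)m,\ -\rho\le x_2+\lfloor m/2\rfloor<0\}$ within $m/(4\rho)$ steps, and therefore using only sites of $Q_0^-$. The rule $U_0$ then infects the next $2m$ rows in turn, losing at most $\rho$ sites at each end per row. This covers $Q_0$.

Call $b$ \emph{bad} in $\eta$ if, for some subset of its parents, the conditional probability of $\{\tilde c_b=0\}$ given $\eta$ on their blocks exceeds $\epsilon$. We fix $m$ such that $2^{|N|}\mu(\tilde c_b=0)/\epsilon\le1/(e|N|)$. By Markov's inequality, $b$ is then bad with probability at most $1/(e|N|)$. Moreover $\mu(\tilde c_b=0)\le\epsilon$, so for any finite $V$,
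\begin{equation}\label{eq:frozen}
\text{each }b\in V\setminus W\text{ is bad and has a parent outside }W.
\end{equation}
If $V$ is the set of blocks meeting $\Lambda$, the other blocks are deterministic and $W=V$. So \eqref{eq:gap} holds in this case too.

\begin{definition}
A block, and each of its sites, is \emph{$\ell$-blocked} if it starts a chain of $\ell$ bad blocks, each a parent of the previous one. Let $\cB_\ell(A)$ be the event that some site of $A$ is $\ell$-blocked. The \emph{cell} $z\in\Z^2$ is the square $m\ell z+\{0,\dots,m\ell-1\}^2$. It is \emph{blocked} if it contains an $\ell$-blocked site. It is a \emph{corner} if it is blocked and none of the cells $z+(i,-2)$ with $|i|\le3M$ is blocked.
\end{definition}

The event $\cB_\ell(A)$ depends only on $A^{+C\ell}$. Badness at different heights is independent, so a given block is $\ell$-blocked with $\mu$-probability at most $e^{-\ell}$.

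\begin{lemma}\label{lem:corner}
For any function $g$, site $x$ and cell $z$,
\begin{align}
\mu(\Var_xg)&\le C\sum_{|y-x|\le C\ell}\cE_y(g)+\mu(g^2\one_{\cB_\ell(x)}),\label{eq:var2d}\\
\mu(g^2\one_{z\text{ is a corner}})&\le C\sum_{|y-m\ell z|\le C\ell}\cE_y(g)+2\ell^2e^{-\ell}\mu(g^2).\label{eq:corner}
\end{align}
\end{lemma}
\begin{proof}
Let $V$ consist of the block of $x$ and its first $\ell-1$ generations of ancestors. By \eqref{eq:frozen}, $x\notin\cW$ implies $\cB_\ell(x)$. Lemma~\ref{lem:poincare} then gives \eqref{eq:var2d}.

Next let $V$ consist of the blocks in the cells $z+[-4M,4M]\times\{-2,-1,0\}$. The event $\cB$ that $z$ is blocked depends only on the cells $z+[-M,M]\times\{-1,0\}$. If one of their blocks is not in $W$, then \eqref{eq:frozen} gives a chain of bad blocks from it to the bottom of $V$. This chain makes some cell $z+(i,-2)$ with $|i|\le3M$ blocked. So if $z$ is a corner, $\cW$ contains all sites on which $\cB$ depends. On such a subcube $\cB$ has probability at most $\ell^2e^{-\ell}$. Therefore the average of $g^2\one_\cB$ on it is at most $2\Var_\cW g$ plus $2\ell^2e^{-\ell}$ times the average of $g^2$. We conclude by \eqref{eq:poincare}.
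\end{proof}

\section{Entropy flux}\label{sec:entropy}
From now on we are in case (a) or (b) of Theorem~\ref{th:mixing}. For $d=1$, a family with an unstable direction is non-cooperative, so \eqref{eq:gap} holds in all cases.

Given a probability measure $\nu=f\mu$ and $A\subset\Z^d$, let $f_A=\mu(f\mid\eta_A)$ and
\[H(A)=\mu(f_A\log f_A),\qquad D(A)=\sum_{x:\,\{x\}^{+\rho}\subset A}\cE_x\big(\sqrt{f_A}\big)\le|A|.\]
We recall some standard properties. By convexity, $\mu(\Var_x\sqrt{f_A})$ is non-decreasing in $A$, and so is each term of $D(A)$. For $A'$ disjoint from $A$, the conditional entropy $H(A\cup A')-H(A)$ is non-decreasing in $A$ and is at least $\mu((\sqrt{f_{A\cup A'}}-\sqrt{f_A})^2)$. The chain rule and the two-point logarithmic Sobolev inequality give, for $A\subset A'\subset A''$,
\begin{equation}\label{eq:chain}
H(A')-H(A)\le C\sum_{x\in A'\setminus A}\mu\big(\Var_x\sqrt{f_{A''}}\big)\le C|A'\setminus A|.
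\end{equation}
Finally, Pinsker's inequality and the bound $f_A\le e^{C|A|}$ give
\begin{equation}\label{eq:pinsker}
2\|\nu-\mu\|_A^2\le H(A)\le C|A|\,\|\nu-\mu\|_A.
\end{equation}

Call $(A_r)_{r\ge0}$ \emph{nested} if $A_r^{+\rho}\subset A_{r+1}$ for all $r$. We then write $H_r=H(A_r)$, $D_r=D(A_r)$, $\Delta H_r=H_{r+1}-H_r$ and $\Delta D_r=D_{r+1}-D_r$. Given $\gamma\in(0,1]$, set
\[\sH=\sum_{r\ge0}e^{-\gamma r}H_r,\qquad\sD=\sum_{r\ge0}e^{-\gamma r}D_r.\]
A dot denotes the derivative along $t\mapsto\nu P_t$ at $t>0$, where $f>0$ by irreducibility.

\begin{lemma}\label{lem:flux}
For any nested family,
\begin{gather}
\dot H_r\le-4D_r+C\sqrt{\Delta D_r\,\Delta H_r},\label{eq:flux}\\
\dot\sH\le-2\sD+C\gamma^2\sH.\label{eq:weighted}
\end{gather}
\end{lemma}
\begin{proof}
Let $A=A_r$ and $A(x)=A\cup\{x\}^{+\rho}$. By reversibility,
\[\dot H(A)=-\sum_{x\in A}\mu\big(c_x\Cov_x(f,\log f_A)\big)=-\sum_{x\in A}\mu\big(c_x\Cov_x(f_{A(x)},\log f_A)\big).\]
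Since $(a-a')\log(a/a')\ge4(\sqrt a-\sqrt{a'})^2$, the sites with $A(x)=A$ contribute at most $-4D_r$.

Let $\partial A$ be the set of the other sites of $A$, and fix $x\in\partial A\cap\Lambda$. Let $a_i$ and $a_i'$ be the values of $f_A$ and $f_{A(x)}$ when $\eta_x=i$. Then $a_i'\le Ca_i$, because $A(x)\setminus A$ has bounded size. The covariance is negative only if $a_1-a_0$ and $a_1'-a_0'$ have opposite signs, say $a_1>a_0$ and $a_0'>a_1'$. In that case $\log(a_1/a_0)\le2(\sqrt{a_1}-\sqrt{a_0})/\sqrt{a_0}$ yields
\begin{align*}
(a_0'-a_1')\log\frac{a_1}{a_0}&\le C\big(\sqrt{a_0'}-\sqrt{a_1'}\big)\big(\sqrt{a_1}-\sqrt{a_0}\big)\\
&\le C\big(\sqrt{a_0'}-\sqrt{a_1'}\big)\Big(\big|\sqrt{a_1}-\sqrt{a_1'}\big|+\big|\sqrt{a_0}-\sqrt{a_0'}\big|\Big).
\end{align*}
By Cauchy--Schwarz, the contribution of $x$ is at most
\[C\,\cE_x\big(\sqrt{f_{A_{r+1}}}\big)^{1/2}\big(H(A(x))-H(A)\big)^{1/2}.\]
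By monotonicity, $\sum_{x\in\partial A}\cE_x(\sqrt{f_{A_{r+1}}})\le\Delta D_r$. Split $\partial A$ into boundedly many classes, within each of which the sets $\{x\}^{+\rho}$ are disjoint. In each class, the conditional entropies $H(A(x))-H(A)$ sum to at most $\Delta H_r$, by monotonicity and the chain rule. Cauchy--Schwarz now gives \eqref{eq:flux}.

Since $\sum_re^{-\gamma r}\Delta D_r\le(e^\gamma-1)\sD$, and similarly for $H$, we get $\dot\sH\le-4\sD+C\gamma\sqrt{\sD\sH}$. This implies \eqref{eq:weighted}.
\end{proof}

The first consequence is that equilibrium retreats at most diffusively.

\begin{lemma}[Persistence]\label{lem:persistence}
Let $A$ be finite and $s,t\ge1$. If $\sigma\le\mu$ on $A^{+s}$, then
\[\big\|\sigma P_t-|\sigma|\mu\big\|_A\le C|A|(s+t)^C\exp\big(-c\min(t,s^2/t)\big).\]
\end{lemma}
\begin{proof}
Let $t_0=\min(t,s/(2v_0))$. Replace $\sigma$ by the product of its marginal on $A^{+s}$ with $\mu$ outside. By finite speed of propagation, this changes the marginal on $A^{+s/2}$ at time $t_0$ by at most $|A^{+s}|e^{-s/2}$. The new measure has density at most $1$, so by \eqref{eq:gap} it is within $e^{-ct_0}$ of $|\sigma|\mu$ at time $t_0$. Hence, up to an admissible error, $\sigma P_{t_0}$ equals $|\sigma|\nu$ for a probability measure $\nu$ whose marginal on $A^{+s/2}$ is $\mu$.

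Take $A_r=A^{+\rho r}$. For $\nu$ we have $H_r=0$ when $r\le s/(2\rho)$, and $H_r\le C|A|r^d$ otherwise. By \eqref{eq:weighted}, at any time up to $t$ the process started from $\nu$ satisfies
\[H(A)\le\sH\le C|A|\gamma^{-d-1}\exp\big(C\gamma^2t-\gamma s/(4\rho)\big).\]
Choose $\gamma=c\min(1,s/t)$ with $c$ small and apply \eqref{eq:pinsker}.
\end{proof}

The second consequence is that, in two dimensions, a region without blocked sites relaxes quickly.

\begin{lemma}[Relaxation]\label{lem:relaxation}
In the setting of Section~\ref{subsec:2d}, let $\ell$ be large and $A$ finite. For any $\nu$,
\[\|\nu P_{\ell^4}-\mu\|_A^2\le\ell^C|A|\bigg(e^{-\ell}+\int_0^{\ell^4}\nu P_t\big(\cB_\ell(A^{+\ell^3})\big)\,dt\bigg).\]
\end{lemma}
\begin{proof}
Take $A_r=A^{+\rho r}$ and $J=\lceil C\ell\rceil$. By \eqref{eq:chain} and \eqref{eq:var2d} with $g=\sqrt{f_{A_{r+J}}}$, at time $t$ we have
\[H_r\le C\ell^2D_{r+J}+C|A_r|\,\nu P_t(\cB_\ell(A_r)).\]
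Let $\gamma=c_1/\ell$ with $c_1\le1$, and bound the probability by $1$ when $\rho r>\ell^3$. This gives $\sH\le C_1\ell^2\sD+E(t)$, where $C_1$ does not depend on $c_1$ and, for large $\ell$,
\[E(t)=\ell^C|A|\big(e^{-\ell}+\nu P_t(\cB_\ell(A^{+\ell^3}))\big).\]
For small $c_1$, \eqref{eq:weighted} becomes $\dot\sH\le-\sH/(C_1\ell^2)+E(t)$. Initially $\sH\le\ell^C|A|$. Integrate and use \eqref{eq:pinsker}.
\end{proof}

\section{Non-cooperative models and Theorem~\ref{th:convergence}}\label{sec:noncoop}
We will use the identity
\begin{equation}\label{eq:abel}
(1-e^{-\gamma})\sH=H_0+\sum_{r\ge0}e^{-\gamma(r+1)}\Delta H_r.
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:mixing}(b)]
Let $v$ be as in \eqref{eq:tube} and let
\[A_r=\Big\{y:\langle y,v\rangle<\min_{x\in\Lambda}\langle x,v\rangle+\rho\|v\|_1r\Big\}.\]
Each site lies in boundedly many of the sets $(x-\mathbb Nv)^{+C}$ with $x\in A_{r+1}\setminus A_r$. So \eqref{eq:chain} and \eqref{eq:tube} give $\Delta H_r\le CD_{r+J}$ for a constant $J$. Since $H_0=0$, \eqref{eq:abel} gives $\gamma\sH\le C\sD$. For a small constant $\gamma$, \eqref{eq:weighted} then yields $\dot\sH\le-c\sH$. Initially $\sH\le Cn^d$, and at all times $H(\Lambda)\le e^{Cn}\sH$. By \eqref{eq:pinsker}, $\tmix(\delta)\le C(n+\log(1/\delta))$.
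\end{proof}

For the rest of the section assume that $[\{0\}]=\Z^d$. We first show that a ball at equilibrium grows.

\begin{lemma}\label{lem:growth}
There exists $C_0\ge1$ such that the following holds for all large $\ell$. If $\sigma\le\mu$ on $B_\ell$ and $|\sigma|\ge1/2$, then $\|\sigma P_{C_0\ell}-|\sigma|\mu\|_{B_{2\ell}}\le Ce^{-c\ell}$.
\end{lemma}
\begin{proof}
Let $\nu=\sigma/|\sigma|$ and $A_r=B_{\ell/2+\rho r}$. We consider times $t\in[\ell,C_0\ell]$. By Lemma~\ref{lem:persistence}, $\|\nu P_t-\mu\|_{A_0}\le Ce^{-c_1\ell}$, with constants depending on $C_0$.

Let $r\le10\ell$ and $x\in A_{r+1}\setminus A_r$. Take a nearest-neighbour path from $0$ to $x$ which is monotone in each coordinate and stays within bounded distance of the segment $[0,x]$. Let $\pi_x$ be its part outside $B_{\ell/4}$. Cut $\pi_x$ into consecutive blocks of $m$ sites, where $(1-q)^m\le1/8$, and let $Q_i^-$ be the block preceding $Q_i$. For suitable $n_0$, we have $\tilde c_i=1$ as soon as $Q_i^-$ contains an infection. So $W$ contains all blocks following the first one that has an infection. Consequently $x\notin\cW$ forces $\ell/5$ specified sites of $A_0$ to be healthy. Decreasing $c_1$ if necessary, this has $\nu P_t$-probability at most $Ce^{-c_1\ell}$.

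Since $|x|\le C\ell$ and the paths avoid $B_{\ell/4}$, each site is near boundedly many of the paths $\pi_x$ with $x\in A_{r+1}\setminus A_r$. By \eqref{eq:chain} and Lemma~\ref{lem:poincare}, for a constant $J$,
\[\Delta H_r\le CD_{r+J}+C\ell^de^{-c_1\ell}\qquad(r\le10\ell),\]
where the constant multiplying $D_{r+J}$ does not depend on $C_0$. For larger $r$ we use $\Delta H_r\le Cr^{d-1}$. Also $H_0\le C\ell^de^{-c_1\ell}$ by \eqref{eq:pinsker}. So for $\gamma\le c_1/10$, \eqref{eq:abel} gives
\[\gamma\sH\le C_1\sD+C_\gamma e^{-9\gamma\ell},\]
with $C_1$ independent of $C_0$ and $\gamma$. Set $C_0=1+10C_1$, and then fix $\gamma$ small enough that \eqref{eq:weighted} yields $\dot\sH\le-\gamma\sH/C_1+Ce^{-9\gamma\ell}$. At time $\ell$ we have $\sH\le C\ell^d$. So at time $C_0\ell$ we have $\sH\le Ce^{-9\gamma\ell}$, and $H(B_{2\ell})\le e^{2\gamma\ell}\sH\le Ce^{-7\gamma\ell}$. We conclude by \eqref{eq:pinsker}.
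\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:convergence}]
Set $c_2=1/(10C_0)$. For $u\in\mathbb R$, let $\Theta(u)\le1$ be the supremum of $\|\delta_\eta P_t-\mu\|_{B_r}$ over all finite $\Lambda$, all $\eta$ with $\eta_0=1$, and all $t,r\ge0$ with $c_2t-r\ge u$. It suffices to show that $\Theta$ decays exponentially, since we can then let $\Lambda\uparrow\Z^d$.

Fix a large $\ell_0$. Set $\ell_i=2^i\ell_0$, $t_0=1$ and $t_{i+1}=t_i+C_0\ell_i$. Starting from $\eta$, boundedly many legal flips infect $B_{\ell_0+\rho}$. One can then heal any subset of $B_{\ell_0}\cap\Lambda$, in decreasing order of the scalar product with an unstable direction. So there is $\varepsilon>0$, depending on $\ell_0$, such that $\delta_\eta P_1=\sigma_0+\sigma_0''$, where $\sigma_0$ has marginal $\varepsilon\mu$ on $B_{\ell_0}$ and $\sigma_0''\ge0$. Using \eqref{eq:split} and Lemma~\ref{lem:growth} for $\sigma_i/\varepsilon$, we inductively write
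\[\sigma_iP_{C_0\ell_i}=\sigma_{i+1}+\sigma_{i+1}'',\qquad\sigma_{i+1}\le\varepsilon\mu\text{ on }B_{\ell_{i+1}},\qquad|\sigma''_{i+1}|\le C\varepsilon e^{-c\ell_i}.\]
For large $\ell_0$, all $\sigma_i$ have mass at least $\varepsilon/2$. Hence $\sum_{i\ge0}|\sigma_i''|\le1-\varepsilon/2$.

Let $\xi$ be the distance from $0$ to the nearest infection. An infected site can heal only if there is another infection within distance $\rho$. So under $\delta_\eta P_t$ the variable $\xi/\rho$ is dominated by a Poisson variable of mean $t$. Since $\sigma_i''\le\delta_\eta P_{t_i}$ and $|\sigma_i''|\le Ce^{-ct_i}$, Cauchy--Schwarz gives, for small $\lambda>0$,
\begin{equation}\label{eq:restart}
\sum_{i\ge0}\int e^{\lambda(c_2t_i+\xi)}\,d\sigma_i''\le1-\frac\varepsilon2+C\lambda\sum_{i\ge0}t_ie^{(C\lambda-c/2)t_i}\le1-\frac\varepsilon4.
\end{equation}

Now let $c_2t-r\ge u>c_2t_1$, and choose $j$ with $t_{j+1}\le t<t_{j+2}$. Then $r\le c_2t\le\ell_j/2$ and $t-t_j\in[C_0\ell_j,3C_0\ell_j]$. We decompose
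\[\delta_\eta P_t=\sigma_jP_{t-t_j}+\sum_{i\le j}\sigma_i''P_{t-t_i}.\]
Apply Lemma~\ref{lem:persistence} to the first term. For the others, use the definition of $\Theta$, centred at the infection nearest to $0$. This gives
\[\|\delta_\eta P_t-\mu\|_{B_r}\le Ce^{-cu}+\sum_{i\le j}\int\Theta(u-c_2t_i-\xi)\,d\sigma_i''.\]
Take $\lambda\le c$. By \eqref{eq:restart}, the finite quantity $\Theta_U=\sup_{u\le U}e^{\lambda u}\Theta(u)$ satisfies $\Theta_U\le C+(1-\varepsilon/4)\Theta_U$. So it is bounded uniformly in $U$.
\end{proof}

\section{Superdiffusive erosion in two dimensions}\label{sec:erosion}
For the rest of the paper we are in the setting of Section~\ref{subsec:2d}. Let $R$ be a large integer and $\ell=\lceil\log^2R\rceil$. Define
\[|x|_*=\frac{|x_1|}{3M}+|x_2|,\qquad A_r=\{x:|x|_*<2\rho r\},\qquad\Pi=A_{6R}\cap\{x_2<0\},\qquad\cF=\cB_\ell(\Pi).\]
The rhombi $A_r$ are nested and $A_0=\varnothing$. The goal of this section is the following.

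\begin{proposition}\label{prop:erosion}
There exists $\alpha\in(0,1)$ such that the following holds for large $R$, with $T=R^{2-\alpha}$. If $\nu P_t(\cF)\le R^{-30}$ for all $t\le\ell T$, then $\|\nu P_t-\mu\|_{A_R}\le1/2$ for some $t\le T$.
\end{proposition}

\subsection{Static estimates}
\begin{lemma}\label{lem:static}
There is an integer $J\in[\ell,C\ell]$ such that, for all $\nu$ and $r\le4R$,
\begin{gather}
\|\nu-\mu\|_{A_r}\le C\sqrt{D_{r+J}}+\nu(\cF),\label{eq:TV}\\
\Delta H_r\le C\sum_{s\le r+J}D_s+CR\,\nu(\cF)+R^{-1}.\label{eq:shield}
\end{gather}
\end{lemma}
\begin{proof}
Let $J=2J'$, where $J'$ is a large constant multiple of $\ell$.

For \eqref{eq:TV}, let $V$ be the set of blocks meeting $A_r^{+C\ell}$, and let $g=\sqrt{f_{A_{r+J}}}$. If a block meeting $A_r$ is not in $W$, then \eqref{eq:frozen} gives a chain of bad blocks from it until it leaves $V$. Within the upper half-plane, passing to a parent decreases $|\cdot|_*$. So the chain visits $\Pi$ within bounded distance of $A_r$, and continues for $\ell$ more steps. Thus $\cW\supset A_r$ outside $\cF$. Let $\bar g$ be the average of $g$ on the subcube. By Cauchy--Schwarz and \eqref{eq:poincare},
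\[\mu\big(\big|g^2-\bar g^2\one_{\cW\supset A_r}\big|\big)\le2\sqrt{\mu(\Var_\cW g)}+\nu(\cF)\le C\sqrt{D_{r+J}}+\nu(\cF).\]
The function $\bar g^2\one_{\cW\supset A_r}$ does not depend on the sites of $A_r$. So $f_{A_r}$ is within the same $L^1$ distance of a constant, and within twice that distance of $1$. This is \eqref{eq:TV}.

For \eqref{eq:shield}, note that a ball of radius $u\ge1$ contains at most $Cu$ sites of the layer $A_{r+1}\setminus A_r$. By \eqref{eq:chain} and \eqref{eq:var2d},
\[\Delta H_r\le C\ell D_{r+J'}+C\sum_{x\in A_{r+1}\setminus A_r}\nu(\cB_\ell(x)).\]
The first term is at most $C\sum_{s=r+J'}^{r+J}D_s$, and the event $\cF$ contributes at most $CR\,\nu(\cF)$ to the second.

Suppose that $\cF$ does not occur and that a site $x$ of the layer is blocked. Start from its cell. As long as the current cell $z$ is not a corner, move to a blocked cell $z+(i,-2)$ with $|i|\le3M$. In the upper half-plane each move has length at most $3Mm\ell$ and decreases $|m\ell z|_*$ by at least $m\ell$. We cannot enter the lower half-plane, since that would produce a blocked cell in $\Pi$. So we stop at a corner $z$. If $s_z$ is the first index with the cell $z$ contained in $A_{s_z}$, then
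\[|x-m\ell z|\le C(r-s_z)+C\ell,\qquad r+J'-s_z\ge\ell.\]
Each corner $z$ therefore accounts for at most $C(r+J'-s_z)_+$ sites of the layer. So the number of blocked sites in the layer is at most $C\sum_{s<r+J'}\#\{\text{corners in }A_s\}$. By \eqref{eq:corner} with $g=\sqrt{f_{A_{s+J'}}}$, the expected number of corners in $A_s$ is at most $CD_{s+J'}+CR^2e^{-\ell}$. This proves \eqref{eq:shield}.
\end{proof}

\subsection{A concave functional of the entropies}
Let $\beta\in(0,1/4]$ be a small constant, to be fixed in the next lemma. Set
\[\theta=\tfrac12-\beta,\qquad h=R^{3/2},\qquad F(x)=\frac{(h+x)^\theta}\theta,\qquad w_r=\Big(1-\frac r{4R}\Big)_+^2,\qquad\Psi(\nu)=\sum_{r\ge0}w_rF(H_r).\]
Write $G_r=h+H_r$ and $a_r=w_rG_r^{-1/2-\beta}$, so that $a_r$ is non-increasing in $r$. For $r\le5R$ we have
\begin{equation}\label{eq:apriori}
D_r\le CR^2,\qquad\Delta H_r\le CR,\qquad h\le G_r\le CR^2,\qquad G_{r+J}\le2G_r.
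\end{equation}
In particular $0\le\Psi\le CR^{2-2\beta}$. By \eqref{eq:flux},
\[\dot\Psi\le\cR:=-4\Gamma+C\sum_ra_r\sqrt{\Delta D_r\,\Delta H_r},\qquad\text{where}\quad\Gamma=\sum_ra_rD_r.\]
The functional $\cR$ is continuous in $\nu$, and $\cR\le CR^3$.

\begin{lemma}\label{lem:drift}
There is a choice of $\beta$ such that, for large $R$ and any $\nu$ with $\nu(\cF)\le R^{-10}$,
\[\cR\le-\Gamma+CR^{-2\beta}.\]
If moreover $D_{r_1}\ge c_1$ and $H_{r_1}\le2h$ for some $r_1\le2R$ and a constant $c_1>0$, then $\Gamma\ge cR^{-3\beta/2}$, with $c$ depending on $c_1$.
\end{lemma}
\begin{proof}
Until $\beta$ is chosen, no constant depends on it. Set $\bar\Gamma=\Gamma+R^{-1/2}$, and $a_s=a_0$ for $s<0$. By \eqref{eq:apriori}, $a_{s-J}\le8a_s$ for $s\le4R-J$, while $a_{s-J}D_s\le CJ^2h^{-1/2}$ for $|s-4R|\le J$. Therefore
\begin{equation}\label{eq:shift}
\sum_ra_rD_{r+1}\le\sum_{s\ge0}a_{s-J}D_s\le C\bar\Gamma.
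\end{equation}
With the convention $0/0=0$, define
\[X=\sum_rw_rG_r^{-\beta}\frac{\Delta D_r}{\sqrt{D_{r+1}}},\qquad Y=\sum_rw_rG_r^{-1-\beta}\Delta H_r\sqrt{D_{r+1}}.\]
By Cauchy--Schwarz, $\cR\le-4\Gamma+C\sqrt{XY}$.

We first bound $Y$. By Cauchy--Schwarz again,
\[Y^2\le\Big(\sum_ra_rD_{r+1}\Big)\Big(\sum_rw_rG_r^{-3/2-\beta}(\Delta H_r)^2\Big).\]
In the second factor, bound one copy of $\Delta H_r$ using \eqref{eq:shield} and exchange the sums. Comparison with an integral, using $G_{r+1}\le2G_r$, gives $\sum_{r\ge r'}w_rG_r^{-3/2-\beta}\Delta H_r\le Ca_{r'}$. So the second factor is at most $C\sum_sa_{s-J}D_s+C/R$. By \eqref{eq:shift},
\begin{equation}\label{eq:Y}
Y\le C\bar\Gamma.
\end{equation}

For $X$, we use $\Delta D_r/\sqrt{D_{r+1}}\le2(\sqrt{D_{r+1}}-\sqrt{D_r})$ and sum by parts, recalling that $D_0=0$. Since
\[w_rG_r^{-\beta}-w_{r+1}G_{r+1}^{-\beta}\le\beta w_rG_r^{-1-\beta}\Delta H_r+\frac{\sqrt{w_r}}{2R}G_r^{-\beta},\]
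we obtain
\begin{equation}\label{eq:X}
X\le2\beta Y+\frac1R\Big(\sum_ra_rD_{r+1}\Big)^{1/2}\Big(\sum_{r<4R}G_r^{1/2-\beta}\Big)^{1/2}\le C\beta\bar\Gamma+CR^{-\beta}\sqrt{\bar\Gamma}.
\end{equation}
Hence $\cR\le-4\Gamma+C\sqrt\beta\,\bar\Gamma+CR^{-\beta/2}\bar\Gamma^{3/4}$. Fix $\beta$ such that $C\sqrt\beta\le1$. By Young's inequality the last term is at most $\bar\Gamma+CR^{-2\beta}$. As $R^{-1/2}\le R^{-2\beta}$, the first claim follows.

For the second claim, note that $w_r\ge1/16$ and $D_r\ge c_1$ for $r_1\le r\le3R$. If $G_{3R}\le6h$, then $\Gamma\ge cRh^{-1/2-\beta}\ge ch^{-\beta}$. Otherwise
\[Y\ge c\sum_{r_1\le r<3R}G_r^{-1-\beta}(G_{r+1}-G_r)\ge c\int_{3h}^{6h}x^{-1-\beta}\,dx\ge ch^{-\beta}.\]
Since $h^{-\beta}=R^{-3\beta/2}\ge R^{-3/8}$, we conclude by \eqref{eq:Y}.
\end{proof}

\begin{remark}\label{rem:d}
The proof of Proposition~\ref{prop:erosion} exploits the gap between the gain $R^{-3\beta/2}$ and the loss $R^{-2\beta}$. The loss comes from the bound $G_r\le CR^2$ in \eqref{eq:X}. In dimension $d$ it would be $R^{d\theta-1}$, which diverges for $d\ge3$ and $\theta$ near $1/2$.
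\end{remark}

\subsection{The maximum principle}
The extra hypothesis in Lemma~\ref{lem:drift} can fail, for example when $\nu$ is a mixture in which the foremost corner has a widely spread position. The next lemma identifies measures for which this does not happen.

\begin{lemma}\label{lem:localised}
Assume that $\Psi(\nu)\le(1-p)\Psi(\nu')+p\Psi(\nu'')$ whenever $\nu=(1-p)\nu'+p\nu''$ for probability measures $\nu',\nu''$ and $p\in(0,1)$. If $r\le R$ and $H_r\ge h$, then $\|\nu-\mu\|_{A_r}>1/2$.
\end{lemma}
\begin{proof}
Suppose that $p=\|\nu-\mu\|_{A_r}\le1/2$. Note that $p>0$, as $H_r>0$. By \eqref{eq:split}, we can write $\nu=(1-p)\nu'+p\nu''$ with $\nu'\le2\mu$ on $A_r$. Denote the corresponding entropies by $H_s'$ and $H_s''$. Then $H'_r\le1$. The usual bound on the entropy of a mixture gives $(1-p)H_s'+pH_s''\le H_s+1$ for all $s$. As $F$ is concave and $F'\le h^{\theta-1}$,
\[(1-p)F(H_s')+pF(H_s'')\le F(H_s)+h^{\theta-1}.\]
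At $s=r$ we can do better. By concavity, $(1-p)F(0)+pF(x/p)$ is non-decreasing in $p$, so
\[(1-p)F(H_r')+pF(H_r'')\le\tfrac12F(0)+\tfrac12F(2H_r)+2h^{\theta-1}\le F(H_r)-ch^\theta.\]
Here we used that $F(x)-\frac12F(0)-\frac12F(2x)$ is increasing in $x$ and equals a positive constant times $h^\theta$ at $x=h$. Summing with the weights $w_s$, we get
\[(1-p)\Psi(\nu')+p\Psi(\nu'')\le\Psi(\nu)+4Rh^{\theta-1}-ch^\theta<\Psi(\nu),\]
since $h=R^{3/2}$. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:erosion}]
Set $\alpha=\beta/5$ and
\[\chi(\nu)=\|\nu-\mu\|_{A_R}-R^{20}\nu(\cF),\qquad\cV(\nu)=\int_0^\infty e^{-t/T}\chi(\nu P_t)\,dt.\]
The function $\cV$ is continuous and convex on the finite-dimensional simplex of probability measures. Let $\nu_*$ maximise $\cV-R^{7\beta/4}\Psi$. By convexity of $\cV$, the measure $\nu_*$ satisfies the assumption of Lemma~\ref{lem:localised}.

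The derivative of $\cV(\nu_*P_t)$ at $t=0$ is $\cV(\nu_*)/T-\chi(\nu_*)$. Also $\Psi(\nu_*P_t)-\Psi(\nu_*)\le\int_0^t\cR(\nu_*P_s)\,ds$. Comparing $\nu_*$ with $\nu_*P_t$ and letting $t\downarrow0$, we obtain
\begin{equation}\label{eq:max}
\cV(\nu_*)/T\le\chi(\nu_*)+R^{7\beta/4}\cR(\nu_*).
\end{equation}
We claim that the right-hand side is at most $1/6$, and consider three cases.

\smallskip\noindent\textbf{Case 1:} $\nu_*(\cF)>R^{-10}$. Then it is at most $1-R^{10}+CR^4<0$.

\smallskip\noindent\textbf{Case 2:} $\nu_*(\cF)\le R^{-10}$ and $\|\nu_*-\mu\|_{A_R}\le1/8$. By Lemma~\ref{lem:drift} it is at most $1/8+CR^{-\beta/4}$.

\smallskip\noindent\textbf{Case 3:} $\nu_*(\cF)\le R^{-10}$ and $\|\nu_*-\mu\|_{A_R}>1/8$. Let $r_0$ be the first $r\le R$ with $H_r\ge h$, or $r_0=R$ if there is none. Using Lemma~\ref{lem:localised} in the former case, we get $\|\nu_*-\mu\|_{A_{r_0}}>1/8$. For $r_1=r_0+J$, \eqref{eq:TV} gives $D_{r_1}\ge c$, and \eqref{eq:apriori} gives $H_{r_1}\le h+CRJ\le2h$. By Lemma~\ref{lem:drift}, the right-hand side of \eqref{eq:max} is at most $1-cR^{\beta/4}+CR^{-\beta/4}<0$.

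\smallskip
This proves the claim. By the choice of $\nu_*$, every $\nu$ satisfies
\[\cV(\nu)\le T/6+R^{7\beta/4}\max\Psi\le T/6+CR^{2-\beta/4}\le T/5.\]
For $\nu$ as in the statement, it follows that
\[\int_0^Te^{-t/T}\|\nu P_t-\mu\|_{A_R}\,dt\le T/5+T(R^{-10}+R^{20}e^{-\ell})\le T/4.\]
Since $(1-1/e)/2>1/4$, the distance cannot exceed $1/2$ throughout $[0,T]$.
\end{proof}

\section{Renormalisation of KCM to an automaton with death}\label{sec:renorm}
We keep the notation of Section~\ref{sec:erosion}. A quantity is \emph{negligible} if it is $O(R^{-i})$ for every $i$, uniformly in $\Lambda$ and the initial condition. Let $\tau=R^{2-\alpha/2}$, and let $L$ be the largest multiple of $m\ell$ not exceeding $R/3$. The \emph{tile} $z\in\Z^2$ is $\sT_z=Lz+\{0,\dots,L-1\}^2$.

\begin{definition}
The tile $z$ is \emph{good} in $\eta$ if $\eta\notin\cB_\ell(\sT_z)$ and the KCM on $\Lambda\cap\sT_z^{+L/8}$, started from $\eta$, spends expected time at most $e^{-\ell/2}$ in $\cB_\ell(\sT_z)$ during $[0,\ell^4]$.
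\end{definition}

Goodness depends only on $\eta$ in $\sT_z^{+L/8}$, and tiles at distance more than $L$ from $\Lambda$ are always good. By stationarity and Markov's inequality, the $\mu$-probability that a given tile is not good is negligible. Set
\[N_1=\{-1,0,1\}^2,\qquad N_2=\big([-K,K]\times[-K,-2]\big)\cap\Z^2.\]
We choose the constant $K\ge2$, independently of $R$, so that the tiles $(0,2)+N_2$ cover $\Pi^{+L}$. Note also that $\sT_{(0,2)}^{+L}\subset A_R$.

\begin{lemma}\label{lem:step}
Let $s\in[\tau,2\tau]$. Assume that all tiles in $z+N_1$, or all tiles in $z+N_2$, are good in $\eta$. Then the $\delta_\eta P_s$-probability that $z$ is not good is negligible.
\end{lemma}
\begin{proof}
Translating $\Lambda$, we may take $z=(0,2)$. It suffices to show that $\|\delta_\eta P_s-\mu\|_{\sT_z^{+L/8}}$ is negligible. Let $A=\sT_z$ in the first case and $A=\Pi$ in the second, so that $A^{+L}$ is covered by good tiles. By finite speed of propagation, the expected time spent by the KCM on $\Lambda$ in $\cB_\ell(A^{+L})$ during $[0,\ell^4]$ is negligible. By Lemma~\ref{lem:relaxation}, so is $\|\delta_\eta P_{\ell^4}-\mu\|_{A^{+L/2}}$. Since $L^2/\tau\ge cR^{\alpha/2}$, \eqref{eq:split} and Lemma~\ref{lem:persistence} show that $\|\delta_\eta P_t-\mu\|_{A^{+L/4}}$ is negligible for all $t\in[2\ell^4,2\tau]$. This settles the first case.

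In the second case we have shown that $\delta_\eta P_t(\cF)\le\zeta$ for these $t$, where $\zeta$ is negligible. Set $t_0=2\ell^4$ and $\sigma_0=\delta_\eta P_{t_0}$. Suppose that we have constructed $t_i\le t_0+iT$ and $\sigma_i\le\delta_\eta P_{t_i}$, with $i<\ell$ and $|\sigma_i|>R^{30}\zeta$. Since $t_0+2\ell T\le\tau/2$, Proposition~\ref{prop:erosion} applies to $\sigma_i/|\sigma_i|$. Together with \eqref{eq:split}, it gives $t_{i+1}\in[t_i,t_i+T]$ and a splitting
\[\sigma_iP_{t_{i+1}-t_i}=\sigma_{i+1}'+\sigma_{i+1},\qquad\sigma_{i+1}'\le\mu\text{ on }A_R,\qquad|\sigma_{i+1}|\le|\sigma_i|/2.\]
When the procedure stops, the remaining mass is at most $\max(R^{30}\zeta,2^{-\ell})$, which is negligible. Each of the at most $\ell$ pieces $\sigma_i'$ evolves for a further time $s-t_i\in[\tau/2,2\tau]$. By Lemma~\ref{lem:persistence}, it is then within a negligible distance of $|\sigma_i'|\mu$ on $\sT_z^{+L/8}$.
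\end{proof}

During time $\tau$ information may cross many tiles, so we coarse-grain once more. Let $j=R^2$. The \emph{supertile} $Z\in\Z^2$ consists of the tiles $jZ+\{0,\dots,j-1\}^2$, and is \emph{good} if all of them are. Define
\[\phi(\omega)=\max\Big(\min_{y\in N_1}\omega_y,\ \min_{y\in N_2}\omega_y\Big).\]
This map does not depend on $R$. It is an eroder: without deaths, at each step the lowest zero moves up by at least $2$ and the highest zero by at most $1$.

\begin{proposition}\label{prop:renorm}
Let $\delta>0$, let $R$ be large depending on $\delta$, and let $s\in[\tau,2\tau]$. Let $\omega_Z(k)$ be the indicator that the supertile $Z$ is good at time $kjs$. Then $\omega$ stochastically dominates the $\phi$-automaton with $\delta$ death started from $\omega(0)$.
\end{proposition}
\begin{proof}
Divide time into \emph{steps} of length $s$. A tile has an \emph{error} in a step if the assumption of Lemma~\ref{lem:step} holds for it at the beginning of the step, but it is not good at the end. For a given step, let $E_Z$ be the union of two events. The first is that some tile in the supertiles $Z+[-K,K]^2$ has an error. The second is that some site within distance $L$ of those supertiles is reached, during the step, from outside the supertiles $Z+[-K-1,K+1]^2$.

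Given the past, $E_Z$ is determined by the randomness of this step in the supertiles $Z+[-K-1,K+1]^2$. Its probability is negligible, by Lemma~\ref{lem:step} and because the side $jL$ of a supertile is much larger than $\tau$. By the Liggett--Schonmann--Stacey theorem, given the past, the field $(E_Z)_Z$ is dominated by an i.i.d.\ field of negligible parameter. Doing this step by step, we may take these i.i.d.\ fields to be independent. Their union over $j$ consecutive steps has parameter at most $\delta$, and we use it to define the deaths.

Suppose that $E_Z$ occurs in none of the $j$ steps between times $kjs$ and $(k+1)js$. Then a tile $z$ of $Z$ is good at the end whenever, for $i=1$ or $i=2$, all tiles of $z+N_i+\dots+N_i$ ($j$ summands) are good at the beginning. These tiles lie in the supertiles $Z+N_i$. So $\omega_Z(k+1)\ge\phi(\omega_{Z+\cdot}(k))$, and we conclude by monotonicity of $\phi$.
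\end{proof}

\section{Assembling Theorems~\ref{th:mixing} and~\ref{th:quench}}\label{sec:assembling}
Let $c_0,\delta_0$ be given by Theorem~\ref{th:Toom} for $\phi$ and $\kappa=2K$. Fix $\delta=\min(\delta_0,1/2)$, and then $R$ large. From now on constants may depend on $R$. Any $t\ge j\tau$ can be written as $kjs$ with $s\in[\tau,2\tau]$ and an integer $k\ge ct$, so Proposition~\ref{prop:renorm} applies at all such times.

Let $\ell'$ be large and suppose that $x$ is $\ell'$-blocked. The first $\ell'-\ell$ blocks of the corresponding chain are $\ell$-blocked, so their supertiles are not good. Hence
\begin{equation}\label{eq:cluster}
\text{on $\cB_{\ell'}(x)$, the supertile of $x$ lies in a cluster of non-good supertiles of diameter at least $c\ell'$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:mixing}]
For the lower bound, start from the all-healthy configuration. A site cannot change before it is reached from outside $\Lambda$. So, with probability tending to $1$, all sites at distance more than $n/4$ from $\Z^d\setminus\Lambda$ are still healthy at time $n/(4v_0)$. The $\mu$-probability of this event tends to $0$.

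The upper bound in case (b), which includes case (a) for $d=1$, was proved in Section~\ref{sec:noncoop}. So let $d=2$. Multiplying $n$ by a constant to allow for the change of coordinates, we may assume that $\Lambda\subset B_n$. Then supertiles $Z\notin[-n,n]^2$ are always good.

Let $\hat\omega$ be obtained from $\bar\omega$ by adding deaths at time $1$ on the $4n+1$ points of $\{0\}\times[-3n,n]$. Its law is that of $\bar\omega$ conditioned on an event of probability $\delta^{4n+1}$. If the automaton vanishes on $[-a,a]\times[a',n]$, then at the next time it vanishes on $[-a-1,a+1]\times[a'+2,n]$. Hence $\hat\omega(n+1)$ vanishes on $[-n,n]^2$. Whatever the initial condition of the KCM, Proposition~\ref{prop:renorm} therefore shows that $\omega(k)$ dominates $\hat\omega(k')$, where $k'=k+n+1$.

A discrepancy between $\hat\omega$ and $\bar\omega$ at time $k'$ can be traced back to time $1$ through discrepancies, all of which are zeros of $\hat\omega$. By Theorem~\ref{th:Toom},
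\[\mathbb P\big(\hat\omega_Z(k')\ne\bar\omega_Z(k')\big)\le\delta^{-4n-1}\delta^{c_0k'}\le e^{-n}\]
as soon as $k\ge Cn$. Take a union bound over $Z\in[-n,n]^2$, and apply \eqref{eq:cluster} and Theorem~\ref{th:Toom} again. For all $\eta$, all $x$ and all $t\ge C_1n$, we get
\[\delta_\eta P_t(\cB_{\ell'}(x))\le Ce^{-c\ell'}+Cn^2e^{-n}.\]
Finally, apply Lemma~\ref{lem:relaxation} from time $C_1n$, with $A=\Lambda$ and with $\ell'=\lfloor n^{1/4}\rfloor$ in place of $\ell$. This gives $\max_\eta\|\delta_\eta P_{(C_1+1)n}-\mu\|_\Lambda\le C\exp(-cn^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quench}]
Start the KCM on a finite $\Lambda$ from the restriction of $\mu_p$. The field $\omega(0)$ has bounded range of dependence. Coupling $\mu_p$ with $\mu_q$ site by site, we see that $\mathbb P(\omega_Z(0)=0)$ is at most $4(jL)^2|p-q|$ plus a negligible quantity. So for $R$ large and then $\varepsilon$ small, the Liggett--Schonmann--Stacey theorem shows that $\omega(0)$ dominates $\mu_{1-\delta}$. That measure in turn dominates $\bar\omega(0)$.

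By Proposition~\ref{prop:renorm}, \eqref{eq:cluster} and Theorem~\ref{th:Toom}, we have $\mu_pP_t(\cB_{\ell'}(x))\le Ce^{-c\ell'}$ for all $x$ and all $t\ge j\tau$. For large $t$, apply Lemma~\ref{lem:relaxation} on the time interval $[t-(\ell')^4,t]$, with $\ell'=\lfloor(t/2)^{1/4}\rfloor$. This gives the claimed bound uniformly in $\Lambda$. Let $\Lambda\uparrow\Z^2$.
\end{proof}

\end{document}
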